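\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=25mm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Disc}{\mathbb{D}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\W}{\mathcal W}
\newcommand{\To}{\mathbf T}
\newcommand{\E}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\U}{\mathcal U}
\def\Re{{\rm Re}\,}
\def\Im{{\rm Im}\,}
\newcommand{\step}[2]{\smallskip\noindent{\bf Step #1:} {\it #2.}}

\begin{document}

\title[Smooth cascades and sharp growth for the half-wave equation]{Smooth infinite cascades and sharp growth of Sobolev norms for the defocusing cubic half-wave equation on the torus}
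\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35B40, 35Q55, 47B35}
\keywords{Half-wave equation, growth of Sobolev norms, Hankel operators, shooting argument}

\begin{abstract}
We show that the fastest possible growth of Sobolev norms for the defocusing cubic half-wave equation on the torus is exponential in time. At every positive mass, there are trigonometric polynomials which generate solutions growing exponentially in $H^s$ for all $s>1/2$ at once. Conversely, no solution in $H^s$, $s>1/2$, grows faster than exponentially. The first result removes the restriction $s<3/2$ from the recent cascades of Chen, and the second one improves the bound $e^{Ct^2}$ of Thirouin.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The half-wave equation on the circle}

We study the large time behavior of the solutions of
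\begin{equation}\label{hw}
i\pa_tu=|D|u+|u|^2u,\qquad (t,x)\in\R\times\T,
\end{equation}
where $\T:=\R/2\pi\Z$ and $D:=-i\pa_x$. With integrals taken against the normalized Lebesgue measure, the flow preserves
$$M(u):=\int|u|^2,\qquad P(u):=\sum_nn|\hat u(n)|^2,\qquad E(u):=\frac12\sum_n|n||\hat u(n)|^2+\frac14\int|u|^4.$$
For every $s\geq\frac12$, \eqref{hw} is globally well-posed in $H^s(\T)$ \cite[Proposition 1]{GG12}. The mass $M$ and the energy $E$ bound $\sup_t\|u(t)\|_{H^{1/2}}$ in terms of $\|u(0)\|_{H^{1/2}}$. We are interested in the norms with $s>\frac12$, on which they give no information.

\subsection{Growth of high Sobolev norms}

The search for orbits which are unbounded in a Sobolev space, or infinite cascades, goes back to Bourgain \cite{Bo00}. For the cubic Schr\"odinger equation, large finite growth on $\T^2$ was obtained in \cite{CKSTT} and unbounded orbits on $\R\times\T^2$ in \cite{HPTV}. Very recently, Chen constructed unbounded orbits on $\T^2$ \cite{Ch3}; see also the announcement \cite{Ch4}.

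For \eqref{hw}, the inequality of Brezis and Gallou\"et \cite{BG} gives a double exponential upper bound. Thirouin \cite{Th17} lowered it to $e^{Ct^2}$ for smooth data. He asked whether a smooth datum can have an orbit which is unbounded, or at least not polynomially bounded, and he left the optimality of his bound open. The existence of unbounded orbits was also raised by G\'erard and Grellier \cite{GG17}.

The closest earlier work is that of Chen \cite{Ch1}, who found the first infinite cascades for \eqref{hw}; see \cite{Ch2} for the line. His solutions are asymptotic to explicit profiles, and they grow exponentially in $H^s$ for $\frac12<s<\frac32$. He also proved that, for generic values of the parameters, they do not belong to $H^{3/2}$. To our knowledge, no cascade for \eqref{hw} was known in $H^s$ for any $s\geq\frac32$, and $e^{Ct^2}$ remained the best upper bound.

\subsection{The Szeg\H{o} equation and its Lax pair}

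Let $\Pi_+$ be the projector onto the nonnegative frequencies. The case $\alpha=0$ of
\begin{equation}\label{szego}
i\pa_tw=\Pi_+(|w|^2w)+\alpha\hat w(0),\qquad w=\Pi_+w,
\end{equation}
is the cubic Szeg\H{o} equation of G\'erard and Grellier, which approximates \eqref{hw} for small data \cite{GG12}. They found two Lax pairs for it, made of Hankel operators \cite{GG10,GGinv}. The trace norm of these operators bounds $\|w\|_{L^\infty}$, which yields an exponential upper bound for smooth solutions. Xu showed that one of the two pairs survives for $\alpha\neq0$, and that for $\alpha>0$ some rational solutions grow exponentially \cite{Xu14,Xu15}. Chen's profiles are these solutions: he observed that \eqref{szego} with $\alpha=2K$ governs the modulations of the plane wave $e^{-iKx}$ in \eqref{hw}.

No Lax pair is known for \eqref{hw}. The point of the present paper is that the defect in Xu's Lax pair can be computed exactly, and estimated for all times with the $H^{1/2}$ norm alone.

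\subsection{Statement of the results}

We begin with the simplest statement.

\begin{theorem}[Smooth cascades at every mass]\label{thm1}
Let $M_0>0$ and $\Lambda_0>0$. There exist a trigonometric polynomial $u_0$ with $M(u_0)=M_0$ and a number $\Lambda_1$ such that the solution of \eqref{hw} with $u(0)=u_0$ satisfies, for every $s>\frac12$,
$$c_s\,e^{(s-\frac12)\Lambda_0t}\leq\|u(t)\|_{H^s}\leq C_s\,e^{(s-\frac12)\Lambda_1t},\qquad t\geq0,$$
with positive constants $c_s$, $C_s$.
\end{theorem}

\noindent{\it A condition of codimension one}. The lower bound comes from a more precise result. Let $K,N$ be integers and $M,Q>0$, with
\begin{equation}\label{adm}
1\leq K<N,\qquad |M+Q-2K|<2\sqrt{MQ}.
\end{equation}
Apart from the exclusion of $N=K$, these are the parameters of \cite{Ch1}. Define $\Lambda>0$ and $\theta_*\in(-\pi,0)$ by
$$2\sqrt{MQ}\,e^{i\theta_*}=2K-M-Q-i\Lambda.$$
For small $\lambda>0$ and $\theta\in\R$, consider a constant plus a peak of width $\lambda$:
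$$V_{\lambda,\theta}(y):=\sqrt{M-Q\lambda}+\sqrt Q\,e^{-i\theta}\frac{\lambda e^{iy}}{1-\sqrt{1-\lambda}\,e^{iy}}.$$

\begin{theorem}[Every nearby curve contains a cascade]\label{thm2}
Assume \eqref{adm} and let $0<\eps<\Lambda$. There exist $\eta,\lambda_0>0$ and, for each $\lambda\in(0,\lambda_0)$, a number $\delta_0>0$ with the following property. Let $\theta\mapsto v_0^\theta$ be a continuous map from $[\theta_*-\eta,\theta_*+\eta]$ to $C^\infty(\T)$ such that
$$\sup_\theta\|v_0^\theta-V_{\lambda,\theta}\|_{H^{1/2}}\leq\delta_0.$$
Then, for at least one $\theta$, the solution of \eqref{hw} with $u(0,x)=e^{-iKx}v_0^\theta(Nx)$ satisfies, for every $s>\frac12$ and some $c_s>0$,
$$\|u(t)\|_{H^s}\geq c_s\,e^{(s-\frac12)(\Lambda-\eps)t},\qquad t\geq0.$$
\end{theorem}

\noindent{\it The upper bound}. The next result holds for all data, with no symmetry or size assumption.

\begin{theorem}[Exponential upper bound]\label{thm3}
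Let $s>\frac12$, and let $u$ solve \eqref{hw} with $u(0)=u_0\in H^s(\T)$. Then
$$\|u(t)\|_{H^s}\leq C'e^{Cs|t|},\qquad t\in\R,$$
where $C$ depends only on $\|u_0\|_{H^{1/2}}$ and $\min(s,1)$, and $C'$ only on $s$ and $\|u_0\|_{H^s}$. If $u_0$ is smooth, then $\|u(t)\|_{H^s}\leq C_se^{(s-\frac12)\Lambda_1|t|}$ for all $s>\frac12$, where $\Lambda_1$ depends only on $\|u_0\|_{H^{1/2}}$.
\end{theorem}

\subsection{Comments on the results}
\leavevmode

\noindent 1. {\it Optimality}. Theorems \ref{thm1} and \ref{thm3} answer Thirouin's question on smooth data, and they determine the maximal growth in every $H^s$, $s>\frac12$, up to the constant in the exponent.

\smallskip\noindent 2. {\it Comparison with \cite{Ch1}}. Chen prescribes the solution at $t=+\infty$, and his datum is whatever the construction produces. We prescribe the datum, up to one real parameter, and we let the peak coexist with a small remainder which need not decay. This is why the threshold $\frac32$ does not appear. For $K=1$ and $Q=M+2$, one has $\Lambda=2\sqrt{2M}$, so that the exponent of \cite[Theorem 1.1]{Ch1} is recovered up to an arbitrarily small loss. On the other hand, we do not obtain an asymptotic equivalent of the norms, as he does.

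\smallskip\noindent 3. {\it What remains open}. Our cascades have their spectrum in $-K+N\Z$. Their mass is arbitrary, but their energy is not small. We do not prove that arbitrarily small data can generate a cascade, nor that cascades are generic, as they are for the Szeg\H{o} equation \cite{GG17}.

\subsection{Strategy of the proof}
\leavevmode

\step{1}{The defect of the Lax pair} In the moving frame of \cite{Ch1}, the Hankel operator $\Gamma$ of the solution $v$ satisfies the Lax equation up to a term which contains the negative-frequency part $g$ of $v$. If a vector $h$ is transported by the Lax pair, the evolution of $(h|v)$ and $(h|1)$ involves the mean of $v$, but none of its pointwise values, apart from error terms containing $g$ (Proposition \ref{propab}). This extends a system written by Xu for \eqref{szego} \cite[Section 1.2]{Xu15}.

\step{2}{Transversality} The function $g$ moves to the left, and it crosses any slowly moving point at a speed bounded from below. The error terms are therefore controlled in $L^2$ in time, without any $L^\infty$ bound (Lemma \ref{lemtrans}).

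\step{3}{Shooting} We apply Step 1 to the leading eigenvector of $\Gamma$. The dynamics reduces to an equation for one angle, with a repelling equilibrium near which the eigenvector concentrates exponentially fast. The conservation laws keep the rest of the solution small, and a connectedness argument, in the spirit of \cite{CMM}, selects a trajectory which never leaves the equilibrium.

\step{4}{The upper bound} We apply Step 1 to a wave packet of width $\lambda$, transported backwards in time. It delocalizes at most exponentially fast, and this bounds a H\"older norm of the solution. A modified energy, in the spirit of \cite{OV,Th17}, then controls every Sobolev norm.

\smallskip
Section \ref{sec2} contains the first two steps. Sections \ref{sec3} and \ref{sec4}, which are independent of each other, contain the last two.

\medskip\noindent{\bf Notations}. We write $\|f\|_q$ for the $L^q$ norm, $(f|k):=\int f\bar k$, $\|f\|_\W:=\sum_n|\hat f(n)|$, $\|f\|_{\dot H^{1/2}}^2:=\sum_n|n||\hat f(n)|^2$ and $\Pi_-:=I-\Pi_+$. The functions $f_{\leq n}$ and $f_{>n}$ are the parts of $f$ with frequencies of modulus $\leq n$ and $>n$. We set $z=e^{iy}$, and we extend the elements of $L^q_+:=\Pi_+L^q$ holomorphically to the unit disc $\Disc$. For $z\in\Disc$,
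$$d:=1-|z|,\qquad \ell:=\log_2(2/d).$$
On $L^2_+$, $S$ is the multiplication by $z$ and $\To_\varphi h:=\Pi_+(\varphi h)$. For $p\in\Disc$, $k_p:=\sqrt{1-|p|^2}\,(1-pz)^{-1}$. For $1<q<\infty$, we use freely that $\Pi_+$ is bounded on $L^q$, that $H^{1/2}\subset L^q$, and that
\begin{equation}\label{Hq}
|f(z)|\lesssim d^{-\frac1q}\|f\|_q\quad(f\in L^q_+),\qquad \|k_p\|_q\sim(1-|p|^2)^{\frac1q-\frac12}.
\end{equation}

\section{The Hankel operator in the moving frame}\label{sec2}

In this section $0\leq K<N$ are integers and all solutions are smooth. The case $K\geq1$ serves in Section \ref{sec3}, and the case $(K,N)=(0,1)$ in Section \ref{sec4}.

\subsection{Co-moving variables}

Following \cite{Ch1}, we write $u(t,x)=e^{-iK(x-t)}v(t,N(x-t))$. Then $\|u\|_{H^s}\sim\|v\|_{H^s}$, and a comparison of Fourier coefficients shows that \eqref{hw} is equivalent to
\begin{equation}\label{eqv}
i\pa_tv=Lv+|v|^2v,\qquad \widehat{Lv}(n):=2\max(K-Nn,0)\,\hat v(n).
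\end{equation}
Note that $Lv$ has no positive frequency. The conservation laws of \eqref{hw} amount to those of
\begin{equation}\label{cons}
\|v\|_2^2,\qquad \mathcal P:=\sum_nn|\hat v(n)|^2,\qquad \mathcal H:=(Lv|v)+\tfrac12\|v\|_4^4.
\end{equation}
Throughout, we set
$$w:=\Pi_+v,\qquad g:=\Pi_-v,\qquad c:=\hat v(0).$$

\subsection{The defect of the Lax pair}

The antilinear involution $Jh:=\bar z\bar h$ satisfies $J\Pi_-=\Pi_+J$. On $L^2_+$, we define $\Gamma_\varphi h:=\Pi_+(\varphi Jh)$, the antilinear Hankel operator with matrix $(\hat\varphi(j+l+1))_{j,l\geq0}$, and
$$\Gamma:=\Gamma_v,\qquad B:=-i\To_{|v|^2}+\tfrac i2\Gamma^2,\qquad \E:=\To_v\Gamma_{\bar g}\To_{\bar v}.$$
Then $(\Gamma h|k)=(\Gamma k|h)$, $\Gamma S=S^*\Gamma$, the operator $B$ is skew-adjoint, and
\begin{equation}\label{pairE}
(\E h|k)=\overline{\int zg\,(\To_{\bar v}h)(\To_{\bar v}k)}.
\end{equation}
We also introduce the linear forms $a(h):=(h|v)$ and $b(h):=(h|1)$.

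\begin{lemma}[Algebraic identities]\label{lemalg}
Let $h\in L^2_+$ and $f:=\To_{\bar v}h$.
\begin{enumerate}
\item {\rm(}Splitting{\rm).} $\bar vh=f+J\Gamma h$.
\item {\rm(}Shift{\rm).} $[\To_\varphi,S]h$ is the constant $\int z\varphi h$. Moreover
\begin{gather}
[\To_{\bar v},S]h=\overline{b(\Gamma h)},\qquad [\To_{|v|^2},S]h=\int zgf+\overline{a(\Gamma h)},\label{comm}\\
\Gamma S^*h=S\Gamma h+\overline{a(h)}-\overline{b(h)}\,w.\label{shift}
\end{gather}
\item {\rm(}Cubic term{\rm).} $\Gamma_{|v|^2v}=\To_{|v|^2}\Gamma+\Gamma\To_{|v|^2}-\Gamma^3+\E$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (1) is $\Pi_-(\bar vh)=J\Pi_+(vJh)$. The identity $\Pi_+(z\varphi h)=z\Pi_+(\varphi h)+\int z\varphi h$ gives the commutator, and \eqref{comm} follows from item (1) and $\int zwf=0$. For \eqref{shift}, we have $\Gamma S^*h=\Pi_+(v\bar h)-\overline{b(h)}w$ and $S\Gamma h=\Pi_+(v\bar h)-\overline{a(h)}$.

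For item (3), let $\mathcal V:=vJ$. Then $\mathcal V^2=|v|^2$ and $\Gamma_{|v|^2v}=\Pi_+\mathcal V^3\Pi_+$. We insert $I=\Pi_++\Pi_-$ twice in this product. The terms in which at least one inserted projector is $\Pi_+$ add up to $\To_{|v|^2}\Gamma+\Gamma\To_{|v|^2}-\Gamma^3$. Since $J\Pi_-=\Pi_+J$ and $Jv=\bar vJ$, the last term $\Pi_+\mathcal V\Pi_-\mathcal V\Pi_-\mathcal V\Pi_+$ equals $\To_v\Gamma_{\bar v}\To_{\bar v}$, and $\Gamma_{\bar v}=\Gamma_{\bar g}$.
\end{proof}

\begin{proposition}[Evolution of $\Gamma$, $a$ and $b$]\label{propab}
If $v$ solves \eqref{eqv}, then
\begin{equation}\label{lax}
\pa_t\Gamma=[B,\Gamma]-i\E.
\end{equation}
If moreover $h\in C^1(\mathcal I,L^2_+)$ on an interval $\mathcal I$, $\zeta:=\pa_th-Bh$ and $f:=\To_{\bar v}h$, then
\begin{align}
i\tfrac d{dt}b(h)&=\tfrac12b(\Gamma^2h)+c\,a(h)+\int gf+i\,b(\zeta),\label{eqb}\\
i\tfrac d{dt}a(h)&=-\tfrac12a(\Gamma^2h)-2K\bar c\,b(h)-\int g\,\bar gf-\overline{\int zg\,\To_{\bar v}\Gamma h}+i\,a(\zeta).\label{eqa}
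\end{align}
\end{proposition}

\begin{proof}
Since $\Gamma_{Lv}=0$ and $\Gamma$ is antilinear, \eqref{lax} is Lemma \ref{lemalg}, item (3). Next, $i\pa_th=\To_{|v|^2}h-\frac12\Gamma^2h+i\zeta$, and by Lemma \ref{lemalg}, item (1),
$$\int|v|^2h=\int vf+\int vJ\Gamma h=c\,a(h)+\int gf+b(\Gamma^2h).$$
This is \eqref{eqb}. Using $i\pa_t\bar v=-\overline{Lv}-|v|^2\bar v$, we get
$$i\tfrac d{dt}a(h)=-\int\overline{Lv}\,h-\int\bar v\,\Pi_-(|v|^2h)-\tfrac12a(\Gamma^2h)+i\,a(\zeta).$$
The first integral is $2K\bar c\,b(h)$. The second one is $\int\bar g|v|^2h=\int\bar gvf+\int\bar gvJ\Gamma h$. Here $\int\bar gwf=0$, and the last term is the conjugate of $\int zg\bar v\,\Gamma h=\int zg\,\To_{\bar v}\Gamma h$. This proves \eqref{eqa}.
\end{proof}

\subsection{Transversality}

Up to conjugation, the integrals in \eqref{pairE}, \eqref{eqb} and \eqref{eqa} all have the form $\int g\Phi$ with $\Phi$ holomorphic. We now estimate them when $\Phi$ is singular at one point $z_0$ of the circle. We measure $\Phi$ by
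$$[\Phi]_{z_0}:=\sup_{z\in\Disc}\,d^{\frac12}\ell^4\,|z-z_0|\,|\Phi(z)|.$$

\begin{lemma}[Transversality]\label{lemtrans}
Let $v$ solve \eqref{eqv} on an interval $\mathcal I$, with $\|v(t)\|_{H^{1/2}}\leq R$. Let $z_0(t)=e^{iy_0(t)}$, with $y_0\in C^1$ and $|y_0'|\leq1$. The following holds for $n\geq2$ and for every subinterval $I$ of length at most $1$, with constants depending only on $R,K,N$.
\begin{enumerate}
\item {\rm(}Tails{\rm).} $\|v_{\leq n}\|_\W\lesssim\sqrt{\log n}$, $\|(|v|^2)_{>n}\|_2\lesssim n^{-\frac12}\sqrt{\log n}$ and $\|(|v|^2v)_{>n}\|_2\lesssim n^{-\frac12}\log n$.
\item {\rm(}High frequencies{\rm).} $\sup_y\|g_{>n}(\cdot,y)\|_{L^2(I)}\lesssim n^{-\frac13}$.
\item {\rm(}Singular pairings{\rm).} There is a function $\G\geq0$ on $\mathcal I$ such that, for all smooth $\Phi\in L^2_+$,
$$\Big|\int g(t)\Phi\Big|\leq\G(t)\,[\Phi]_{z_0(t)}.$$
It satisfies $\|\G\|_{L^2(I)}\lesssim1$, and $\|\G\|_{L^2(I)}$ tends to $0$ with $\sup_I\|v-c\|_2$, at a rate depending only on $R,K,N$.
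\end{enumerate}
\end{lemma}

\begin{proof}
\step{1}{Tails} The first bound is the Cauchy--Schwarz inequality. By the Sobolev embedding, $\|v_{>n}\|_{2j}\lesssim n^{-\frac1{2j}}$ for $j=1,2,3$. We split each factor $v$ at the frequency $n/3$. The product of the low parts has no frequency above $n$, and the other products obey the stated bounds.

\step{2}{Traces} Let $F:=\Pi_-(|v|^2v)$. Then $\pa_tg=2N\pa_yg-2iKg-iF$, so the free evolution is a translation at speed $2N$, times a phase. The derivative of $t\mapsto y_0(t)+2Nt$ lies in $[1,2N+1]$. A change of variables, the Duhamel formula and the Minkowski inequality give, for every bounded Fourier multiplier $m(D)$,
\begin{equation}\label{trace}
\sup_y\big\|(m(D)g)(t,y_0(t)+y)\big\|_{L^2_t(I)}\lesssim\sup_I\big(\|m(D)g\|_2+\|m(D)F\|_2\big).
\end{equation}
With $y_0=0$ and item (1), this proves item (2).

\step{3}{Pairings} For $0<\varrho<1$, let $G_\varrho:=(2|D|+1)\varrho^{|D|}g$. Since $\int_0^1(2n+1)\varrho^{2n}d\varrho=1$,
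$$\int g\Phi=\int_0^1\!\!\int_\T G_\varrho(y)\,\Phi(\varrho e^{iy})\,\frac{dy}{2\pi}\,d\varrho.$$
With $d=1-\varrho$, the pointwise bound of item (3) therefore holds for
$$\G(t):=\int_0^1\!\!\int_\T\frac{|G_\varrho(t,y_0(t)+y)|}{d^{1/2}\ell^4\,|\varrho e^{iy}-1|}\,\frac{dy}{2\pi}\,d\varrho.$$
Let $\epsilon:=\sup_I\|v-c\|_2$. Then $\|g\|_2\leq\epsilon$ and $\|F\|_2\leq\||v|^2v-|c|^2c\|_2\lesssim\|v-c\|_4\lesssim\epsilon^{1/2}$. Together with item (1), summed over dyadic frequencies, this shows that for $m(D)=(2|D|+1)\varrho^{|D|}$ the right hand side of \eqref{trace} is $\lesssim\min(d^{-1/2}\ell,\,d^{-1}\epsilon^{1/2})$. Since $\int_\T|\varrho e^{iy}-1|^{-1}dy\lesssim\ell$, the Minkowski inequality yields
$$\|\G\|_{L^2(I)}\lesssim\int_0^1\min\big(d^{-1}\ell^{-2},\,d^{-\frac32}\epsilon^{\frac12}\big)\,d\varrho.$$
The function $d^{-1}\ell^{-2}$ is integrable, and we conclude by dominated convergence.
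\end{proof}

\section{Construction of smooth cascades}\label{sec3}

In this section we prove Theorem \ref{thm2} and the lower bound of Theorem \ref{thm1}. We assume \eqref{adm} and we fix an exponent $q\geq20$. Implicit constants depend on $K,N,M,Q,q$, but not on the small parameter $\delta$ below.

\subsection{The leading eigenvector}

Let $\sigma=\sigma_1\geq\sigma_2\geq\dots$ be the singular values of $\Gamma$, so that $\sum_j\sigma_j^2=\sum_{n\geq1}n|\hat v(n)|^2$. The operator $\Gamma$ is symmetric for $\Re(\cdot|\cdot)$ and anticommutes with $i$, so its eigenvalues as a real-linear operator are the numbers $\pm\sigma_j$. If $\sigma>\sigma_2$, there is a unit vector $\phi$, unique up to sign, with $\Gamma\phi=\sigma\phi$. It is smooth when $v$ is. We set
$$a:=a(\phi),\qquad b:=b(\phi),\qquad f:=\To_{\bar v}\phi,\qquad p:=(S^*\phi|\phi).$$
For small $\delta>0$, let $\U_\delta$ be the set of smooth functions $v$ such that
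$$\big|\|v\|_2^2-M\big|\leq\delta,\qquad|\sigma^2-Q|\leq\delta,\qquad\|g\|_{\dot H^{1/2}}^2+\sum_{j\geq2}\sigma_j^2\leq\delta^2,\qquad|b|\leq\delta.$$
On $\U_\delta$ we have $\|v\|_{H^{1/2}}\lesssim1$. Moreover
\begin{equation}\label{mass}
\|w-c\|_2^2=\|\Gamma1\|_2^2\leq\sigma^2|b|^2+\sigma_2^2,
\end{equation}
so that $\|v-c\|_2\lesssim\delta$ and $|c|^2=M+O(\delta)$.

We need three classical facts on Hankel operators \cite[Chapters 1 and 4]{Pe}. By the Adamyan--Arov--Krein theorem, there is a Hankel operator $\Gamma_1$ of rank at most one with $\|\Gamma-\Gamma_1\|=\sigma_2$. By Kronecker's theorem, $\Gamma_1h=\beta(k_{p_1}|h)k_{p_1}$ for some complex number $\beta$ and some $p_1\in\Disc$. By Nehari's theorem, $\Gamma-\Gamma_1=\Gamma_\varphi$ with $\|\varphi\|_\infty=\sigma_2$.

\begin{lemma}[The leading eigenvector]\label{lemeig}
If $\delta$ is small enough and $v\in\U_\delta$, the following holds.
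\begin{enumerate}
\item {\rm(}Resolvent{\rm).} Let $\mathcal R$ be the inverse of $\sigma-\Gamma$ on $\{h:\Re(h|\phi)=0\}$, extended by $0$ on $\R\phi$. It is symmetric for $\Re(\cdot|\cdot)$, and its norms on $L^2_+$ and $L^q_+$ are $\lesssim1$.
\item {\rm(}Scale and phase{\rm).} $0<|b|^2\leq1-|p|^2\leq2|b|^2$ and $|a/b-\bar c|=\sigma+O(\delta)$.
\item {\rm(}Localization{\rm).} $\|(1-pz)\phi\|_q+\|(1-pz)f\|_{q/2}\lesssim|b|$.
\item {\rm(}Sobolev norms{\rm).} For every $s>\frac12$, $\|v\|_{H^s}\gtrsim_s|b|^{-(2s-1)\frac q{q+2}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
\step{1}{Resolvent} Let $m$ be $q$, $2q$ or one of their conjugate exponents. Since $|\beta|\leq2\sigma$, the equation $\sigma\phi=\Gamma_1\phi+\Gamma_\varphi\phi$ gives $\sigma\|\phi\|_m\leq2\sigma\|k_{p_1}\|_m+C\delta\|\phi\|_m$. Hence $\|\phi\|_m\lesssim\|k_{p_1}\|_m$, and $\|\phi\|_m\|\phi\|_{m'}\lesssim1$ by \eqref{Hq}. It follows that
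$$\Gamma'h:=\Gamma h-\sigma(\phi|h)\phi=\Gamma_\varphi h+\Gamma_1h-\sigma(\phi|h)\phi$$
defines an operator of norm $\lesssim1$ on $L^{2q}_+$. Its norm on $L^2_+$ is $\sigma_2\leq\delta$. By the Riesz--Thorin theorem, applied to the linear map $h\mapsto\overline{\Gamma'\Pi_+h}$, its norm on $L^q_+$ is at most $\sigma/2$ when $\delta$ is small. Item (1) follows from
$$\mathcal Rh=(\sigma-\Gamma')^{-1}\big(h-(h|\phi)\phi\big)+\frac i{2\sigma}\Im(h|\phi)\,\phi.$$

\step{2}{Scale and phase} Let $r:=S\phi-\bar p\phi$. Then $(r|\phi)=0$ and $\|r\|_2^2=1-|p|^2$, and $r\neq0$ because $S$ has no eigenvector. From $\Gamma S=S^*\Gamma$ we get
\begin{equation}\label{Sphi}
S^*\phi=p\phi+\sigma^{-1}\Gamma r,\qquad(\Gamma r|\phi)=0,\qquad\|\Gamma r\|_2\leq\delta\|r\|_2.
\end{equation}
Taking norms, $1-|b|^2=|p|^2+\sigma^{-2}\|\Gamma r\|_2^2$. Thus $|b|^2\leq\|r\|_2^2\leq|b|^2(1+O(\delta^2))$. We now apply $\Gamma$ to the first identity of \eqref{Sphi} and use \eqref{shift}:
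\begin{equation}\label{eqr}
(\sigma^2-\Gamma'^2)r=(\sigma^2-\Gamma^2)r=\sigma(\bar bw-\bar a).
\end{equation}
Therefore $\|\bar bw-\bar a\|_2=\sigma|b|(1+O(\delta^2))$. Since $\|\bar bw-\bar a\|_2^2=|b|^2\big(|a/b-\bar c|^2+\|w-c\|_2^2\big)$, item (2) follows.

\step{3}{Localization} By item (2), $|a|\lesssim|b|$, so \eqref{eqr} and Step 1 give $\|r\|_q\lesssim|b|$. By \eqref{Sphi} and \eqref{comm},
$$(1-pz)\phi=b+\sigma^{-1}z\,\Gamma'r,\qquad(1-pz)f=\To_{\bar v}\big((1-pz)\phi\big)+p\sigma\bar b.$$
This proves item (3).

\step{4}{Sobolev norms} By item (3) and \eqref{Hq}, $|\phi(z)|\lesssim|b|d^{-1/q}|1-pz|^{-1}$. Integrating $|\phi|^2$ on the circle $d=\frac1{n+2}$, we get $|\widehat{\phi^2}(n)|\lesssim|b|^2(n+1)^{1+2/q}$. We split $v$ at a frequency $n\geq1$ in $\sigma=\int\bar zv\bar\phi^2$. The Cauchy--Schwarz inequality gives
$$\sigma\leq C|b|^2n^{1+\frac2q}\|v\|_{H^{1/2}}+\|v_{>n}\|_\infty\leq C|b|^2n^{1+\frac2q}+C_sn^{\frac12-s}\|v\|_{H^s}.$$
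It remains to choose $n$ so that the first term on the right equals $\sigma/2$.
\end{proof}

\subsection{The reduced dynamics}

The number $\xi:=ca/b$ does not depend on the sign of $\phi$. By Lemma \ref{lemeig}, item (2), $|\xi-M|=\sqrt{MQ}+O(\delta)$ on $\U_\delta$. We define
$$\psi:=\arg\big(e^{-i\theta_*}(\xi-M)\big)\in(-\pi,\pi],\qquad\Omega(\psi):=M+Q-2K+2\sqrt{MQ}\cos(\theta_*+\psi).$$
By the definition of $\theta_*$, we have $\Omega(0)=0$ and $\Omega'(0)=\Lambda$.

\begin{proposition}[Reduced dynamics]\label{propred}
Let $v$ solve \eqref{eqv}, with $v(t)\in\U_\delta$ and $|\psi(t)|<\pi$ on an interval $\mathcal I$. If $\delta$ is small, then
$$\frac{d\psi}{dt}=\Omega(\psi)+E_1,\qquad\frac d{dt}\log|b|^2=-\Omega'(\psi)+E_2,\qquad\frac{d\sigma}{dt}=|b|^{\frac12}E_3,$$
where, for $t_1\leq t_2$ in $\mathcal I$,
$$\int_{t_1}^{t_2}\big(|E_1|+|E_2|+|E_3|\big)\,dt\leq\mu(\delta)(1+t_2-t_1).$$
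The number $\mu(\delta)$ is independent of $v$ and $\mathcal I$, and it tends to $0$ with $\delta$.
\end{proposition}

\begin{proof}
\step{1}{Motion of the eigenvector} The eigenvalue $\sigma$ is simple, so $\sigma$ and $\phi$ can be taken smooth in time. Let $\zeta:=\pa_t\phi-B\phi$. Then $\Re(\zeta|\phi)=0$, since $B$ is skew-adjoint. Differentiating $\Gamma\phi=\sigma\phi$ with \eqref{lax}, we find $(\sigma-\Gamma)\zeta+\sigma'\phi=-i\E\phi$, that is,
\begin{equation}\label{zeta}
\sigma'=\Im(\E\phi|\phi),\qquad\zeta=\mathcal R(-i\E\phi).
\end{equation}

\step{2}{The peak moves slowly} We differentiate $\bar p=(S\phi|\phi)$. The terms containing $\Gamma^2\phi=\sigma^2\phi$ cancel. With Lemma \ref{lemalg}, item (2), \eqref{Sphi} and $\Re(\zeta|\phi)=0$, there remains
$$\bar p'=i\bar b\int z|v|^2\phi+\sigma^{-1}(\zeta|\Gamma r)+(r|\zeta).$$
Hence $|p'|\lesssim|b|(1+\|\zeta\|_2)$. By H\"older's inequality, Lemma \ref{lemeig} and \eqref{Hq},
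$$\|\zeta\|_2\lesssim\|\E\phi\|_2\lesssim\|\phi\|_4\lesssim|b|\,(1-|p|^2)^{\frac14-\frac1q-1}\lesssim|b|^{-\frac12-\frac2q}.$$
So $|p'|\lesssim\delta^{1/4}$, and Lemma \ref{lemtrans} applies with $z_0:=\bar p/|p|$. As $\|v-c\|_2\lesssim\delta$, the norm $\|\G\|_{L^2(I)}$ tends to $0$ with $\delta$, uniformly over the intervals $I$ of length at most $1$.

\step{3}{Error terms} For $z\in\Disc$ we have $|z-z_0|\leq2|1-pz|$, and $|f(z)|\lesssim|b|d^{-2/q}|1-pz|^{-1}$ by Lemma \ref{lemeig}, item (3). Since $4/q<1/4$,
\begin{equation}\label{fk}
[fk]_{z_0}\lesssim|b|\,\|k\|_{q/2},\qquad k\in L^{q/2}_+.
\end{equation}
Using also $|1-pz|\geq\max(1-|p|,d)\gtrsim|b|^{3/2}d^{1/4}$, we get $[f^2]_{z_0}\lesssim|b|^{1/2}$. By \eqref{zeta} and \eqref{pairE}, this gives $|\sigma'|\lesssim|b|^{1/2}\G$.

For $k\in\{1,i,w,iw\}$, we have $\Re(\zeta|k)=\Re(-i\E\phi|\mathcal Rk)$ and $\|\To_{\bar v}\mathcal Rk\|_{q/2}\lesssim1$. Hence $|a(\zeta)|+|b(\zeta)|\lesssim|b|\G$, by \eqref{pairE} and \eqref{fk}. The three integrals in \eqref{eqb} and \eqref{eqa}, with $h=\phi$, are bounded in the same way by \eqref{fk} with $k=1,\bar g,\sigma z$. We obtain
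$$ib'=\tfrac{\sigma^2}2b+ca+O(|b|\G),\qquad ia'=-\tfrac{\sigma^2}2a-2K\bar cb+O(|b|\G).$$

\step{4}{The angle} By \eqref{eqv}, $ic'=2Kc+\int|v|^2v=(2K+M)c+O(\delta)$. Therefore
\begin{align*}
i\xi'&=-\xi^2+(2K+M-Q)\xi-2KM+O(\delta+\G)\\
&=-(\xi-M)^2-(M+Q-2K)(\xi-M)-MQ+O(\delta+\G).
\end{align*}
Since $\xi-M=\sqrt{MQ}\,e^{i(\theta_*+\psi)}+O(\delta)$, we deduce
$$\psi'=\Im\frac{\xi'}{\xi-M}=\Omega(\psi)+O(\delta+\G),\qquad(\log|b|^2)'=2\,\Im\xi+O(\G)=-\Omega'(\psi)+O(\delta+\G).$$
Thus $|E_j|\lesssim\delta+\G$, and we cover $[t_1,t_2]$ by intervals of length at most $1$.
\end{proof}

The rest of the solution is controlled by the conservation laws. This is where $N>K$ is needed.

\begin{lemma}[Coercivity]\label{lemcoer}
Let $\mathcal D:=\mathcal H-2K\|v\|_2^2-\frac12\|v\|_2^4$, which is conserved by \eqref{cons}. If $\sigma>\sigma_2$, then
$$\sum_{j\geq2}\sigma_j^2=\mathcal P-\sigma^2+\|g\|_{\dot H^{1/2}}^2,\qquad2(N-K)\|g\|_{\dot H^{1/2}}^2\leq\mathcal D+2K(\mathcal P-\sigma^2)+2K\sigma^2|b|^2.$$
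\end{lemma}

\begin{proof}
The identity is $\mathcal P=\sum_j\sigma_j^2-\|g\|_{\dot H^{1/2}}^2$. Next, $(Lv|v)=2K\big(\|v\|_2^2-\|w-c\|_2^2\big)+2N\|g\|_{\dot H^{1/2}}^2$ and $\|v\|_4\geq\|v\|_2$. By \eqref{mass}, $\mathcal D\geq2N\|g\|_{\dot H^{1/2}}^2-2K\sigma^2|b|^2-2K\sum_{j\geq2}\sigma_j^2$, and we insert the identity.
\end{proof}

\subsection{The shooting argument}

\begin{proof}[Proof of Theorem \ref{thm2}]
\step{1}{Parameters} We choose $\eta\in(0,1)$ such that $\Omega'\geq\Lambda-\frac\eps4$ on $[-2\eta,2\eta]$. We choose $q\geq20$ such that $\frac q{q+2}(\Lambda-\frac\eps2)\geq\Lambda-\eps$. We then choose $\delta$ so small that Lemma \ref{lemeig} and Proposition \ref{propred} apply, with $\mu:=\mu(\delta)\leq\min(\frac\eps4,\frac\eta8,\frac{\Lambda\eta}8)$.

For $v=V_{\lambda,\theta}$, set $p_0:=\sqrt{1-\lambda}$. Then $g=0$ and $\Gamma h=\sqrt Q\,e^{-i\theta}(k_{p_0}|h)k_{p_0}$, so that $\phi=\pm e^{-i\theta/2}k_{p_0}$ and
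$$\|v\|_2^2=M,\quad\sigma^2=\mathcal P=Q,\quad\sigma_2=0,\quad|b|^2=\lambda,\quad\xi=c\big(c+\sqrt Q\,p_0e^{i\theta}\big).$$
Moreover $\|v-c\|_\infty\leq2\sqrt Q$ and $\|v-c\|_2^2=Q\lambda$. Hence $\mathcal D\to0$ and $\psi\to\theta-\theta_*$ as $\lambda\to0$, uniformly for $|\theta-\theta_*|\leq\eta$. All these quantities are continuous in $H^{1/2}$ near $V_{\lambda,\theta}$. Given $\delta_1>0$, we may therefore take $\lambda_0$ small, and then $\delta_0$ small depending on $\lambda$, so that every $v_0^\theta$ lies in $\U_{\delta_1}$ and satisfies
$$|\mathcal D|+|\mathcal P-Q|\leq\delta_1,\qquad|\psi-(\theta-\theta_*)|\leq\tfrac\eta4.$$

\step{2}{Only the angle can exit} Let $v$ solve \eqref{eqv} with $v(0)=v_0^\theta$. Let $T_\theta$ be the supremum of the times $T$ such that $v\in\U_\delta$ and $|\psi|<2\eta$ on $[0,T]$. By Proposition \ref{propred}, for $0\leq t<T_\theta$,
\begin{equation}\label{decay}
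|b(t)|^2\leq e^\mu\,\delta_1^2\,e^{-(\Lambda-\frac\eps2)t}.
\end{equation}
Summing over unit intervals, we deduce $|\sigma(t)-\sigma(0)|\lesssim\delta_1^{1/2}$. Lemma \ref{lemcoer} then gives $\|g\|_{\dot H^{1/2}}^2+\sum_{j\geq2}\sigma_j^2\lesssim\delta_1^{1/2}$. We fix $\delta_1$ so small that these bounds imply $v(t)\in\U_{\delta/2}$ on $[0,T_\theta)$. Consequently, $T_\theta<\infty$ forces $|\psi(T_\theta)|=2\eta$.

\step{3}{Connectedness} Let $\mathcal O_\pm$ be the set of $\theta$ such that $\pm\psi(t)>\frac\eta2$ for some $t\in[0,T_\theta)$. These sets are open in $[\theta_*-\eta,\theta_*+\eta]$, by Step 2 and the continuity of the flow in $H^1$. They contain $\theta_*\pm\eta$, respectively.

They are also disjoint. Indeed, suppose that $\psi(t_1)>\frac\eta2$. As long as $\psi\geq\frac\eta4$ after $t_1$, we have $\Omega(\psi)\geq\frac{\Lambda\eta}8\geq\mu$, hence $\psi(t)\geq\psi(t_1)-\mu>\frac{3\eta}8$. So $\psi$ stays above $\frac\eta4$ on $[t_1,T_\theta)$. The case $\psi(t_1)<-\frac\eta2$ is symmetric.

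Since the interval is connected, some $\theta$ belongs to neither set. For this value, $|\psi|\leq\frac\eta2$ on $[0,T_\theta)$, so $T_\theta=+\infty$. The theorem follows from \eqref{decay} and Lemma \ref{lemeig}, item (4).
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm1}]
Take $M=M_0$, an integer $K$ with $8KM_0>\Lambda_0^2$, $N=K+1$ and $Q=M_0+2K$. Then \eqref{adm} holds and $\Lambda^2=8KM_0$. We apply Theorem \ref{thm2} with $\eps=\Lambda-\Lambda_0$, with some $\lambda<\lambda_0$, and with
$$v_0^\theta:=\sqrt{M_0}\,\frac{(V_{\lambda,\theta})_{\leq n}}{\|(V_{\lambda,\theta})_{\leq n}\|_2}.$$
This curve of trigonometric polynomials is admissible when $n$ is large enough.
\end{proof}

\section{The exponential upper bound}\label{sec4}

In this section we prove Theorem \ref{thm3}, which also gives the upper bound of Theorem \ref{thm1}. We take $(K,N)=(0,1)$, so that $v(t,y)=u(t,y+t)$, and $u$ is any smooth solution. We fix $R\geq1$, depending only on $\|u_0\|_{H^{1/2}}$, with $\sup_t\|v(t)\|_{H^{1/2}}\leq R$. Unless stated otherwise, constants depend only on $R$.

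\subsection{Dyadic estimates}

Let $\Delta_k$ be the projector onto the frequencies $n$ with $2^k\leq n+1<2^{k+1}$, and write $k\vee l:=\max(k,l)$. For $h\in L^2_+$,
\begin{equation}\label{point}
|h(z)|\leq\sum_{k\geq0}2^{\frac k2}|z|^{2^k-1}\|\Delta_kh\|_2.
\end{equation}
We use the frequency envelope, in the sense of \cite{Tao},
$$\epsilon_k:=\sum_l2^{-\frac{|k-l|}4}2^{\frac l2}\|\Delta_lw\|_2.$$
It satisfies $\epsilon_l\leq2^{|k-l|/4}\epsilon_k$ and $\sum_k\epsilon_k^2\leq R_1^2$, with $R_1$ a fixed multiple of $R$. In the block $(k,l)$ of a Hankel or Toeplitz matrix, each Fourier coefficient of the symbol occurs at most $2^{\min(k,l)}$ times. Hence the operator norms on $L^2$ satisfy
\begin{equation}\label{blocks}
\|\Delta_k\Gamma\Delta_l\|\lesssim2^{-\frac{|k-l|}2}\epsilon_{k\vee l},\qquad\|\Delta_k\To_{\bar v}\Delta_l\|\lesssim2^{-\frac{|k-l|}2}\sqrt{1+k\vee l}.
\end{equation}
Here we bounded the blocks by their Hilbert--Schmidt norms, except for the Toeplitz blocks with $|k-l|\leq1$, for which we used $\|v_{\leq n}\|_\W\lesssim\sqrt{\log n}$.

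\begin{lemma}[Powers of the Hankel operator]\label{lempow}
There is a constant $C_0\geq1$ such that, for $j\geq0$ and $z\in\Disc$,
$$|(\Gamma^jw)(z)|+|(\To_{\bar v}\Gamma^jw)(z)|\leq C_0^{j+1}e^{\frac12\sqrt\ell}.$$
\end{lemma}

\begin{proof}
Let $\varpi_k:=\exp\big(\frac1{10R_1}\sum_{l\leq k}\epsilon_l\big)$. Then $\varpi_k\leq e^{\sqrt{k+1}/10}$ and $\varpi_{k+1}\leq2^{1/4}\varpi_k$. Moreover $\epsilon_l\varpi_l\leq20R_1(\varpi_l-\varpi_{l-1})$, with $\varpi_{-1}:=1$, so that $\sum_{l\leq k}\epsilon_l\varpi_l\lesssim\varpi_k$. Suppose that $2^{l/2}\|\Delta_lh\|_2\leq\epsilon_l\varpi_l$ for all $l$, as is the case for $h=w$. By \eqref{blocks},
$$2^{\frac k2}\|\Delta_k\Gamma h\|_2\lesssim\epsilon_k\sum_{l\leq k}\epsilon_l\varpi_l+\sum_{l>k}2^{k-l}\epsilon_l^2\varpi_l\lesssim\epsilon_k\varpi_k.$$
By induction, $2^{k/2}\|\Delta_k\Gamma^jw\|_2\leq C^{j+1}e^{\sqrt k/10}$. By \eqref{blocks} again, applying $\To_{\bar v}$ costs at most a factor $C(1+k)^{3/2}$ in this bound. We conclude with \eqref{point}.
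\end{proof}

To absorb the factor $e^{\frac12\sqrt\ell}$, we need slightly more than $L^2$ regularity. The following weight is large enough for this, and flat enough to be propagated with a bounded rate:
$$\omega(n):=\exp\sqrt{\log_2(n+2)},\qquad\|h\|_\omega:=\|\omega(D)h\|_2\lesssim\|h\|_{H^{1/2}}.$$

\begin{lemma}[The weighted norm]\label{lemw}
For smooth $h\in L^2_+$, the following holds.
\begin{enumerate}
\item {\rm(}Boundedness{\rm).} $\|\Gamma h\|_\omega+\|S^*h\|_\omega\lesssim\|h\|_\omega$.
\item {\rm(}Pointwise bound{\rm).} $|(\To_{\bar v}h)(z)|\lesssim d^{-\frac12}\ell^{\frac12}e^{-\sqrt\ell}\,\|h\|_\omega$.
\item {\rm(}Commutator{\rm).} $\|[\omega(D),\To_{|v|^2}]h\|_2\lesssim\|h\|_\omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
On the block $k$ we have $\omega\sim e^{\sqrt k}$, and $e^{|\sqrt k-\sqrt l|}\lesssim2^{|k-l|/8}$. So \eqref{blocks} gives item (1). It also gives $\|\Delta_k\To_{\bar v}h\|_2\lesssim\sqrt{1+k}\,e^{-\sqrt k}\|h\|_\omega$, and item (2) follows from \eqref{point}.

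For item (3), let $\varphi:=|v|^2$. We must bound on $\ell^2$ the matrix with entries $\hat\varphi(n-n')\big(\frac{\omega(n)}{\omega(n')}-1\big)$. Consider its block $(k,l)$, and let $m:=k\vee l$. If $|k-l|\leq1$, then
$$\Big|\frac{\omega(n)}{\omega(n')}-1\Big|\lesssim\frac{|n-n'|}{2^m\sqrt{1+m}},\qquad\sum_{|j|\leq2^{m+1}}|j||\hat\varphi(j)|\lesssim2^m\sqrt{1+m},$$
the second bound by Lemma \ref{lemtrans}, item (1). By the Schur test, the block has norm $\lesssim1$. If $|k-l|\geq2$, then $|n-n'|>2^{m-1}$, and the same item bounds the Hilbert--Schmidt norm of $\Delta_k\To_\varphi\Delta_l$ by $C2^{-|k-l|/2}\sqrt{1+m}$. On the other hand,
$$\Big|\frac{\omega(n)}{\omega(n')}-1\Big|\lesssim\frac{|k-l|}{\sqrt{1+m}}\,2^{\frac{|k-l|}8}.$$
So every block has norm $\lesssim2^{-|k-l|/4}$, which proves item (3).
\end{proof}

\subsection{Localization of a wave packet}

Fix $T\geq0$ and $p\in\Disc$ with $|p|\geq\frac12$. Let $\lambda:=1-|p|^2$ and $z_0:=\bar p/|p|$. We define $h$ and $f$ by
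$$\pa_th=Bh,\qquad h(T)=k_p,\qquad f:=\To_{\bar v}h.$$
These functions are smooth, and $\|h(t)\|_2=1$. The next result shows that the low frequencies of $h$ and $f$ remain small for a time of order $\log\frac1\lambda$.

\begin{proposition}[Localization]\label{proploc}
For $0\leq t\leq T$ and $z\in\Disc$,
$$|h(t,z)|+|f(t,z)|\lesssim e^{CT}\lambda^{\frac13}d^{-\frac32}.$$
\end{proposition}

\begin{proof}
\step{1}{The unknowns} For $m\geq0$, let
$$h_m:=\Gamma^mh,\qquad f_m:=\To_{\bar v}h_m,\qquad r_m:=(z-z_0)h_m,\qquad a_m:=a(h_m),\qquad b_m:=b(h_m).$$
Note that $|b_m|=|r_m(0)|\leq\|r_m\|_\omega$. Since $S^*h_m=\bar z_0(h_m-S^*r_m)$, the identities \eqref{shift} and \eqref{comm} give
\begin{equation}\label{rec}
r_{m+1}=-z_0\Gamma S^*r_m-\overline{a_m}+\overline{b_m}\,w,\qquad(z-z_0)f_m=\To_{\bar v}r_m-\overline{b_{m+1}}.
\end{equation}
By Lemma \ref{lemw}, $\|r_{m+1}\|_\omega\leq C_1(\|r_m\|_\omega+|a_m|)$. We fix $\nu>0$, depending only on $R$, with $\nu\max(C_0,C_1,\|\Gamma\|)\leq\frac12$, and we set
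$$X(t):=\|r_0\|_\omega+\sum_{m\geq0}\nu^m|a_m|,\qquad\rho_m:=\|r_m\|_\omega+\|r_{m+1}\|_\omega.$$
The series converges, and the recursion gives $\sum_m\nu^m\rho_m\lesssim X$. By \eqref{rec} and Lemma \ref{lemw}, item (2),
\begin{equation}\label{fm}
|z-z_0||f_m(z)|\lesssim d^{-\frac12}\ell^{\frac12}e^{-\sqrt\ell}\rho_m.
\end{equation}
Let $\G$ be given by Lemma \ref{lemtrans} for the fixed point $z_0$. For smooth $k\in L^2_+$, \eqref{fm} implies
\begin{equation}\label{gfk}
\Big|\int gf_mk\Big|\lesssim\G\,\rho_m\sup_{z\in\Disc}e^{-\frac12\sqrt\ell}|k(z)|.
\end{equation}
The supremum is $\lesssim1$ for $k=z$ and for $k=\bar g$, because $|\bar g(z)|\lesssim\sqrt\ell$ by \eqref{point}. It is $\lesssim C_0^j$ for $k=z\To_{\bar v}\Gamma^jw$, by Lemma \ref{lempow}.

\step{2}{Evolution} By \eqref{lax},
$$\pa_th_m=Bh_m+\zeta_m,\qquad\zeta_m:=\sum_{j+l=m-1}\Gamma^j(-i\E h_l).$$
By the symmetry of $\Gamma$, $|a(\zeta_m)|\leq\sum_{j+l=m-1}|(\E h_l|\Gamma^jw)|$. We apply \eqref{eqa} with $K=0$, and then \eqref{pairE} and \eqref{gfk}:
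$$|a_m'|\leq\tfrac12|a_{m+2}|+C\G\Big(\rho_m+\rho_{m+1}+\sum_{j+l=m-1}C_0^j\rho_l\Big).$$
Since $\nu C_0\leq\frac12$, this gives $\sum_m\nu^m|a_m'|\lesssim(1+\G)X$. Next, by \eqref{comm},
$$i\pa_tr_0=\To_{|v|^2}r_0-\tfrac12r_2-\overline{a_1}-\int zgf_0.$$
The operator $\To_{|v|^2}$ is self-adjoint, so Lemma \ref{lemw}, item (3), and \eqref{gfk} give $|\frac d{dt}\|r_0\|_\omega|\lesssim(1+\G)X$. Since $\int_0^T\G\,dt\lesssim1+T$, the Gronwall lemma yields $X(t)\lesssim e^{CT}X(T)$ on $[0,T]$.

\step{3}{Final values} We have
$$r_0(T)=-z_0\sqrt\lambda\,\Big(1-\frac{(1-|p|)\bar z_0z}{1-pz}\Big),$$
whose $H^{1/2}$ norm is $\lesssim\sqrt\lambda$. By Lemma \ref{lempow},
$$|a_m(T)|=|(k_p|\Gamma^mw)|=\sqrt\lambda\,|(\Gamma^mw)(\bar p)|\lesssim C_0^m\lambda^{\frac13}.$$
Hence $X(T)\lesssim\lambda^{1/3}$. The proposition follows from $|z-z_0|\geq d$, from $|r_0(z)|\leq d^{-1/2}\|r_0\|_2$, and from \eqref{fm} with $m=0$.
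\end{proof}

\subsection{A H\"older estimate}

From this point on, factors $e^{CT}$ are harmless whenever they come with a positive power of $\lambda$. We may thus use crude bounds on $\|v\|_\infty$.

\begin{proposition}[Exponential bound in a H\"older space]\label{prophol}
Let $\frac12<s_0\leq1$ and $\gamma:=\frac1{12}(s_0-\frac12)$. For $T\geq0$,
$$\|u(T)\|_{C^\gamma}\leq C\big(1+\|u_0\|_{H^{s_0}}\big)e^{CT},$$
where $C$ depends only on $R$ and $s_0$.
\end{proposition}

\begin{proof}
In this proof the constants also depend on $s_0$.

\step{1}{A crude bound} We have $\frac d{dt}\|v\|_{H^{s_0}}\lesssim\|v\|_\W^2\|v\|_{H^{s_0}}$. Splitting the frequencies as in \cite{BG} gives $\|v\|_\W^2\lesssim\log(2+\|v\|_{H^{s_0}})$. Hence $A:=1+\sup_{[0,T]}\|v\|_\W$ satisfies
$$A^2\lesssim e^{CT}\log(2+\|u_0\|_{H^{s_0}}).$$

\step{2}{An identity} Let $p,\lambda,h,f$ be as above. A direct computation gives $(\Gamma k_p|k_p)=\lambda\,\pa_zw(\bar p)$. By \eqref{lax}, $\frac d{dt}(\Gamma h|h)=-i(\E h|h)$. By \eqref{pairE}, we get
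\begin{equation}\label{bloch}
\lambda|\pa_zw(T,\bar p)|\leq\Big|\int\bar z\,u_0\,\overline{h(0)}^{\,2}\Big|+\int_0^T\Big|\int zgf^2\Big|\,dt,
\end{equation}
where $h(0)$ is the value of $h$ at time $0$. We split $u_0$ and $g$ at the frequency $n:=2\lambda^{-1/8}$.

\step{3}{Low frequencies} By Proposition \ref{proploc} and the Cauchy inequalities, the $j$-th Fourier coefficients of $h^2$ and $f^2$ are $\lesssim e^{CT}\lambda^{2/3}(j+1)^3$. The contribution of the low frequencies to \eqref{bloch} is therefore $\lesssim e^{CT}\lambda^{2/3}n^4\lesssim e^{CT}\lambda^{1/6}$.

\step{4}{High frequencies} Since $\|h\|_2=1$, the function $(u_0)_{>n}$ contributes at most $Cn^{\frac12-s_0}\|u_0\|_{H^{s_0}}$. For $g_{>n}$, we write $f=\To_{\bar w}h+\bar gh$. As $Lw=0$, we have $\|\pa_tw\|_\infty\leq A^3$. Moreover $\|\pa_th\|_2\lesssim A^2$, so that $\|\pa_t(\To_{\bar w}h)\|_2\lesssim A^3$. Integrating in time on an interval $I\subset[0,T]$ of length at most $1$, and using $|\bar gh|\leq A|h|$, we obtain $\|\sup_{t\in I}|f|\|_2\lesssim A^3$. By Lemma \ref{lemtrans}, item (2),
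$$\int_I\!\int|g_{>n}||f|^2\,dt\leq\big\|\sup_I|f|\big\|_2^2\,\sup_y\|g_{>n}(\cdot,y)\|_{L^1(I)}\lesssim A^6n^{-\frac13}.$$

\step{5}{Conclusion} Altogether, $|\pa_zw(T,\bar p)|\lesssim(1+\|u_0\|_{H^{s_0}})e^{CT}\lambda^{\gamma-1}$ for $\frac12\leq|p|<1$, and this bound is trivial for $|p|<\frac12$. By the theorem of Hardy and Littlewood \cite[Theorem 5.1]{Du}, a holomorphic function whose derivative is at most $Yd^{\gamma-1}$ has a $C^\gamma$ seminorm $\lesssim_\gamma Y$. This bounds $\Pi_+u(T)$. The negative frequencies are treated by applying the same bound to the solution $u(t,-x)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm3}}

\begin{proof}
By the symmetry $u(t)\mapsto\bar u(-t)$ and the continuity of the flow in $H^s$, it is enough to treat smooth data and positive times. Let $s_0:=\min(s,1)$ and $T\geq0$. Let $Y:=C(1+\|u_0\|_{H^{s_0}})e^{CT}\geq1$ be the bound for $\|u\|_{C^\gamma}$ on $[0,T]$ given by Proposition \ref{prophol}. Implicit constants now depend on $R$ and $s$.

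\step{1}{An equation with smooth coefficients} Let $n\geq Y^{2/\gamma}$, and let $0\leq\chi\leq1$ be a smooth function, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Set $u^\flat:=\chi(D/n)u$ and $u^\sharp:=u-u^\flat$. Then $\|u^\flat\|_\infty\lesssim Y$ and $\|u^\sharp\|_\infty\lesssim Yn^{-\gamma}$. We write
\begin{gather*}
|u|^2u=Vu+Z\bar u+F,\qquad V:=2|u^\flat|^2,\qquad Z:=(u^\flat)^2,\\
F:=-2|u^\flat|^2u^\flat+2u^\flat|u^\sharp|^2+\overline{u^\flat}(u^\sharp)^2+|u^\sharp|^2u^\sharp.
\end{gather*}
The tame product estimate gives $\|F\|_{H^s}\lesssim Y^2n^{-\gamma}\|u\|_{H^s}+n^{s+2}$. The spectra of $V$ and $Z$ lie in $[-4n,4n]$, and $\|V\|_\W+\|Z\|_\W\lesssim n$, $\|\pa_tZ\|_\W\lesssim n^2$. It follows that $\|[\la D\ra^s,V]u\|_2\lesssim n^2\|u\|_{H^{s-1}}+n^{s+1}$, and likewise for $Z$. So $U:=\la D\ra^su$ solves
$$i\pa_tU=|D|U+VU+Z\bar U+F_1,\qquad\|F_1\|_2\lesssim Y^2n^{-\gamma}\|U\|_2+n^2\|U\|_{H^{-1}}+n^{s+2}.$$

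\step{2}{Modified energy} Since $V$ is real, $\frac d{dt}\|U\|_2^2=2\,\Im\int(Z\bar U^2+F_1\bar U)$. To remove the first term, let
$$\mathcal Q:=\Re\int Z\,\bar U\,\la D\ra^{-1}\bar U,\qquad\mbox{so that}\qquad|\mathcal Q|\lesssim n\|U\|_2\|U\|_{H^{-1}}.$$
We have $\pa_t\bar U=i|D|\bar U+F_2$, with $\|F_2\|_2\lesssim n\|U\|_2+\|F_1\|_2$. The commutator $[|D|,Z]$ on $L^2$ and the multiplication by $Z$ on $H^{-1}$ both have norm $\lesssim n^2$. Hence
$$\frac{d\mathcal Q}{dt}=\Re\Big(2i\int Z\bar U^2\Big)+O\big(n^2\|U\|_{H^{-1}}(\|U\|_2+\|F_2\|_2)\big),$$
and therefore
\begin{equation}\label{moden}
\Big|\frac d{dt}\big(\|U\|_2^2+\mathcal Q\big)\Big|\lesssim\|U\|_2\|F_1\|_2+n^2\|U\|_{H^{-1}}\big(n\|U\|_2+\|F_1\|_2\big).
\end{equation}

\step{3}{Conclusion} Let $X:=\sup_{[0,T]}\|U\|_2$, and suppose that $X\geq n^{4s+4}$. Splitting at the frequency $n^4$, we get $\|U\|_{H^{-1}}\leq n^{-4}X+n^{4s}\|u\|_2\lesssim n^{-4}X$. Then $\|F_1\|_2\lesssim Y^2n^{-\gamma}X$, and \eqref{moden} gives
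$$X^2\leq\|u_0\|_{H^s}^2+C_s(1+T)Y^2n^{-\gamma}X^2,$$
with a constant $C_s\geq1$. We choose $n:=(2C_s(1+T)Y^2)^{1/\gamma}$. We have then proved that, in all cases,
$$X\leq\max\big(\sqrt2\,\|u_0\|_{H^s},\,n^{4s+4}\big).$$
Since $4s+4\leq12s$, and since $\gamma$ and the exponent in $Y$ depend only on $R$ and $s_0$, this is the first assertion of the theorem. For smooth data, the second assertion follows from $s\leq2(s-\frac12)$ when $s\geq1$, and from $\|u\|_{H^s}\leq\|u\|_{H^{1/2}}^{2-2s}\|u\|_{H^1}^{2s-1}$ when $\frac12<s<1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bo00} J. Bourgain, \emph{Problems in Hamiltonian PDE's}, Geom. Funct. Anal., Special Volume, Part I (2000), 32--56.

\bibitem{BG} H. Brezis and T. Gallou\"et, \emph{Nonlinear Schr\"odinger evolution equations}, Nonlinear Anal. 4 (1980), 677--681.

\bibitem{Ch1} X. Chen, \emph{Infinite cascades for the defocusing cubic half-wave equation on the torus}, arXiv:2609.24930.

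\bibitem{Ch2} X. Chen, \emph{Infinite cascades for the cubic nonlinear half-wave equation on the line}, arXiv:2609.27813.

\bibitem{Ch3} X. Chen, \emph{Infinite cascades for the defocusing cubic nonlinear Schr\"odinger equation on the square torus}, arXiv:2611.24906.

\bibitem{Ch4} X. Chen, \emph{A note on the sharp growth of Sobolev norms for the defocusing cubic NLS on the square torus}, arXiv:2612.24938.

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, \emph{Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation}, Invent. Math. 181 (2010), 39--113.

\bibitem{CMM} R. C\^ote, Y. Martel and F. Merle, \emph{Construction of multi-soliton solutions for the $L^2$-supercritical gKdV and NLS equations}, Rev. Mat. Iberoam. 27 (2011), 273--302.

\bibitem{Du} P. L. Duren, \emph{Theory of $H^p$ spaces}, Academic Press, 1970.

\bibitem{GG10} P. G\'erard and S. Grellier, \emph{The cubic Szeg\H{o} equation}, Ann. Sci. \'Ec. Norm. Sup\'er. 43 (2010), 761--810.

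\bibitem{GGinv} P. G\'erard and S. Grellier, \emph{Invariant tori for the cubic Szeg\H{o} equation}, Invent. Math. 187 (2012), 707--754.

\bibitem{GG12} P. G\'erard and S. Grellier, \emph{Effective integrable dynamics for a certain nonlinear wave equation}, Anal. PDE 5 (2012), 1139--1155.

\bibitem{GG17} P. G\'erard and S. Grellier, \emph{The cubic Szeg\H{o} equation and Hankel operators}, Ast\'erisque 389 (2017).

\bibitem{HPTV} Z. Hani, B. Pausader, N. Tzvetkov and N. Visciglia, \emph{Modified scattering for the cubic Schr\"odinger equation on product spaces and applications}, Forum Math. Pi 3 (2015), e4.

\bibitem{OV} T. Ozawa and N. Visciglia, \emph{An improvement on the Br\'ezis--Gallou\"et technique for 2D NLS and 1D half-wave equation}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 33 (2016), 1069--1079.

\bibitem{Pe} V. V. Peller, \emph{Hankel operators and their applications}, Springer, 2003.

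\bibitem{Tao} T. Tao, \emph{Global regularity of wave maps I. Small critical Sobolev norm in high dimension}, Int. Math. Res. Not. (2001), 299--328.

\bibitem{Th17} J. Thirouin, \emph{On the growth of Sobolev norms of solutions of the fractional defocusing NLS equation on the circle}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 34 (2017), 509--531.

\bibitem{Xu14} H. Xu, \emph{Large-time blowup for a perturbation of the cubic Szeg\H{o} equation}, Anal. PDE 7 (2014), 717--731.

\bibitem{Xu15} H. Xu, \emph{The cubic Szeg\H{o} equation with a linear perturbation}, arXiv:1508.01500.

\end{thebibliography}

\end{document}
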